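\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\EE{\mathbb E}\def\PP{\mathbb P}\def\RR{\mathbb R}\def\TT{\mathbb T}
\def\cL{\mathcal L}\def\cI{\mathcal I}\def\cO{\mathcal O}\def\cC{\mathcal C}
\def\cV{\mathcal V}\def\cA{\mathcal A}\def\cE{\mathcal E}
\def\sH{\mathsf H}\def\sE{\mathsf E}\def\sQ{\mathsf Q}\def\sC{\mathsf C}
\def\sx{\mathsf x}\def\sy{\mathsf y}\def\sg{\mathsf g}\def\sfb{\mathsf b}
\def\eps{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{The mean field limit of the three-dimensional\\ $O(N)$ sigma model}
\author{Claude}
\date{Autonomous unpublished manuscript}
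\maketitle

\begin{abstract}
We identify the large $N$ limit of the renormalised system
$$
(\partial_t+m-\Delta)\Phi_i=-\frac{\lambda}{N}\sum_{j=1}^N\Phi_j^2\,\Phi_i+\sqrt2\,\xi_i,\qquad 1\le i\le N,
$$
on the three-dimensional torus, for all $m>0$ and $\lambda>0$. The limit is a singular equation of McKean--Vlasov type. We prove that it is globally well posed and that each component converges to it at the rate $N^{-1/2}$. We also show that the Gibbs measure stays at bounded Wasserstein distance from $N$ independent free fields, with no large mass or small coupling assumption. The proofs regard the system as one Hilbert space valued equation, as Bailleul, Catellier and Delarue did for mean field rough differential equations.

\medskip\noindent\textbf{Keywords.} Singular stochastic PDEs, large $N$ limit, propagation of chaos, paracontrolled calculus
\end{abstract}

\section{Introduction}

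The large $N$ analysis of vector-valued quantum fields goes back to Wilson \cite{Wilson}, and its rigorous study in the continuum to Kupiainen \cite{Kupiainen}. The basic example is the $O(N)$ linear sigma model. With $\cL:=\partial_t+m-\Delta$ and independent space-time white noises $\xi_i$, its Langevin dynamics reads formally
\begin{equation}\label{eq:formal}
\cL\Phi_i=-\frac{\lambda}{N}\sum_{j=1}^N\Phi_j^2\,\Phi_i+\sqrt2\,\xi_i .
\end{equation}
This is a mean field system whose particles are random distributions. After renormalisation, one expects each of them to converge to the solution of
\begin{equation}\label{eq:MF}
\cL\Psi=-\lambda\,\mu\,\Psi+\sqrt2\,\xi\quad;\quad \mu:=\EE\big[\Psi^2-Z^2\big],
\end{equation}
where $Z$ is the stationary solution of $\cL Z=\sqrt2\,\xi$.

Shen, Smith, Zhu and Zhu \cite{SSZZ} proved this on the two-dimensional torus. They also proved that the marginals of the Gibbs measure converge to the free field when $m$ is large. Delgadino and Smith \cite{DS} recently removed that restriction and treated the infinite volume, still in dimension two. In dimension three, Shen, Zhu and Zhu \cite{SZZ} proved tightness of the marginals of the Gibbs measure, and their convergence under the condition $m\ge1+c_0\lambda(1+\lambda^{59})$. They left the convergence of the dynamics aside, and asked in \cite[Section 1.4]{SZZ} whether the measures converge for all $(m,\lambda)$; see also the survey \cite{Shen}. To our knowledge, neither the well-posedness of \eqref{eq:MF} nor the convergence of the non-stationary dynamics was known in dimension three, for any $\lambda>0$.

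The two-dimensional arguments meet two obstacles. The energy estimate of \cite{SSZZ} requires $\Phi_i-\Psi_i$ to be in $H^1$, whereas this difference now has less than half a derivative. The argument of \cite{DS} bounds the entropy of the Gibbs measure relative to the free field, and this entropy now diverges with the ultraviolet cut-off.

To state our results, fix $m,\lambda>0$ and a smooth, even, compactly supported function $\chi:\RR^3\to[0,1]$ with $\chi(0)=1$. For $\eps\in[0,1]$, set $\xi_i^\eps:=\chi(\eps D)\xi_i$ and let $Z_i=Z_i^\eps$ be the stationary solution of $\cL Z_i=\sqrt2\,\xi_i^\eps$ on $\TT^3$. Its law $\gamma_\eps$ at a fixed time is Gaussian, with covariance function $\Gamma$ whose Fourier coefficients are $g(p):=\chi(\eps p)^2/(m+|p|^2)$. So $\gamma_0$ is the free field. For $\eps>0$, set
$$
a:=\Gamma(0),\qquad b:=\frac13\int_{\TT^3}\Gamma^3,\qquad \beta:=\frac{6(N+2)}{N^2}\,b .
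$$
The renormalised form of \eqref{eq:formal} is
\begin{equation}\label{eq:system}
\cL\Phi_i=-\lambda\Big(\frac1N\sum_{j=1}^N\Phi_j^2-\frac{N+2}{N}\,a\Big)\Phi_i-\lambda^2\beta\,\Phi_i+\sqrt2\,\xi_i^\eps .
\end{equation}
We write $\|\cdot\|_\alpha$ for the norm of the H\"older--Besov space $\cC^\alpha$.

\medskip\noindent\textbf{Assumption on the data --} \textit{The pairs $\omega_i=(\phi_i,\xi_i)$, $i\ge1$, are independent and identically distributed, and $\|\phi_i\|_{-3/5}$ has moments of all orders. The restriction of $\xi_i$ to positive times is independent of the pair formed by $\phi_i$ and the restriction of $\xi_i$ to negative times.}
\medskip

This covers smooth deterministic data as well as data with the regularity of the free field. The meaning of \eqref{eq:MF} is given in Definition \ref{def:solution}.

\begin{thm}\label{thm:MF}
For every $\eps\in[0,1]$, equation \eqref{eq:MF} with noise $\xi^\eps_i$ and initial condition $\phi_i$ has a unique global solution $(\Psi_i^\eps,\mu^\eps)$. One has
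$$
\sup_{\eps\in[0,1]}\ \sup_{t>0}\ (t\wedge1)^{3/5}\|\mu^\eps_t\|_\infty<\infty,
$$
and, for every $T$, $\sup_{t\le T}\|\Psi_i^\eps(t)-\Psi_i^0(t)\|_{-3/5}$ tends to $0$ with $\eps$ in every $L^q(\Omega)$, $q<\infty$.
\end{thm}

Our main result is the following propagation of chaos estimate.

\begin{thm}\label{thm:main}
Let $\Phi$ solve \eqref{eq:system}, with $\max_i\EE\|\Phi_i(0)-\phi_i\|_{-3/5}^2\le C_0/N$. For all $T>0$ and $q\ge1$, and for $2\le A\le\sqrt N$, the difference $U_1:=\Phi_1-\Psi_1^\eps$ satisfies
$$
\PP\Big(\sup_{0<t\le T}\big\{\|U_1(t)\|_{-3/5}+t^{21/40}\|U_1(t)\|_{9/20}\big\}>\frac{A}{\sqrt N}\Big)\le\frac{C}{(\log A)^q}.
$$
The constant $C$ depends only on $m,\lambda,\chi,T,q,C_0$ and on bounds for the moments of $\|\phi_1\|_{-3/5}$. It does not depend on $N$ or on $\eps\in(0,1]$.
\end{thm}

By lower semicontinuity, the estimate passes to the renormalised solution obtained by letting $\eps\to0$ at fixed $N$ \cite{Hairer,CC}, with $\Psi_1^0$ in place of $\Psi_1^\eps$. The index $1$ plays no special role, so any $k$ components converge to $k$ independent solutions of \eqref{eq:MF}. The rate is optimal for this coupling, see Remark \ref{rem:sharp}.

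The Gibbs measure with cut-off $\eps>0$ is $\nu^{N,\eps}(d\varphi)\propto e^{-N\cV(\varphi)}\gamma_\eps^{\otimes N}(d\varphi)$, where
$$
\cV(\varphi):=\int_{\TT^3}\Big\{\frac\lambda4|\varphi|^4-\frac12\Big(\lambda\frac{N+2}Na-\lambda^2\beta\Big)|\varphi|^2\Big\},\qquad|\varphi|^2:=\frac1N\sum_{i=1}^N\varphi_i^2 .
$$

\begin{thm}\label{thm:Gibbs}
There is a constant $C=C(m,\lambda,\chi)$ such that, for all $N\ge1$ and $\eps\in(0,1]$, the measures $\nu^{N,\eps}$ and $\gamma_\eps^{\otimes N}$ have an exchangeable coupling $(\varphi,W)$ with
$$
\sum_{i=1}^N\EE\Big[\|\varphi_i-W_i\|_{H^{2/5}}^2+\|\varphi_i-W_i\|_{-3/5}^2\Big]\le C .
$$
Hence $(\nu^{N,\eps})_\eps$ is tight in $(H^{-3/5})^N$. The $k$-component marginal $\nu^N_k$ of any limit point as $\eps\to0$ satisfies $\mathbb W_2(\nu^N_k,\gamma_0^{\otimes k})^2\le Ck/N$, for the cost $\sum_{i\le k}\|\cdot\|^2_{H^{2/5}}$.
\end{thm}

This answers the question of \cite{SZZ} for the measure defined by a Fourier cut-off; we do not compare different regularisations. Theorem \ref{thm:Gibbs} also says that $\nu^{N,\eps}$ is an admissible initial law in Theorem \ref{thm:main}, with $\phi_i=Z_i(0)$ and $\Psi_i=Z_i$. So the dynamics started from the Gibbs measure converges to the free dynamics at every coupling. None of our constants is claimed to be uniform in the volume.

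Our starting point is an idea of Bailleul, Catellier and Delarue \cite{BCD}. They solve mean field rough differential equations by lifting the law to a space of random variables, after Lions. A tagged particle and the whole population then form a single controlled path, over an enhanced noise that contains the products of independent copies of the noise. In \cite{BCD2} they read a particle system as such an equation over the probability space $\{1,\dots,N\}$, following Tanaka \cite{Tanaka}, and compare it with its limit by Sznitman's coupling \cite{Sznitman}. Bailleul and Moench \cite{BM} carried this approach to singular equations of parabolic Anderson type. We set up the corresponding structure for \eqref{eq:system} in Section \ref{sec:structure}. The system becomes one $\Phi^4_3$ equation with values in a Hilbert space, for which the paracontrolled estimates of Section \ref{sec:controlled} do not depend on $N$.

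Global results are obtained in \cite{BCD} for bounded coefficients, by means of the tail estimates of \cite{CLL}. Neither is available here. We prove instead in Section \ref{sec:MF} an a priori bound for the limit equation alone. A maximum principle bounds $\EE[(\Psi-Z)^2]$ by $\EE[(\Psi-Z)Z]$, and the Markov property of $Z$ bounds the latter by its own power $3/4$. As in Moinat and Weber's work \cite{MoW}, the time scale is chosen as a function of the size of the solution. In Section \ref{sec:chaos} we show that $N$ copies of the limit solve the lifted equation up to a paracontrolled defect of size $N^{-1/2}$. We conclude by a stability estimate based on the ansatz of \cite{CC,MW}, so no a priori bound on the particle system is needed. Section \ref{sec:Gibbs} applies the variational method of Barashkov and Gubinelli \cite{BG} in the same Hilbert space. The new point there is to keep the interaction with the frequencies below $N^{1/8}$ in the form of a square. Everything else is then small as $N\to\infty$, whatever $m$ and $\lambda$.

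\medskip\noindent\textbf{Notations.}

$\bullet$ The torus $\TT^3=(\RR/2\pi\mathbb Z)^3$ carries its normalised measure. We set $e_p(x):=e^{ip\cdot x}$, $\la p\ra^2:=m+|p|^2$ and $\kappa:=1/100$.

$\bullet$ We set $P_t:=e^{t(\Delta-m)}$, $(If)_t:=\int_0^tP_{t-s}f_s\,ds$ and $(\cI f)_t:=\int_{-\infty}^tP_{t-s}f_s\,ds$.

$\bullet$ The Littlewood--Paley blocks are $\Delta_j$, and $\|f\|_\alpha:=\sup_j2^{j\alpha}\|\Delta_jf\|_\infty$. Bony's decomposition is $fg=f\prec g+f\circ g+f\succ g$, where $f$ carries the low frequencies in $f\prec g$.

$\bullet$ Implicit constants never depend on $N$ or $\eps$. For a random variable $F$ we write $F=\cO(c)$ if $\|F\|_{L^q(\Omega)}\le C_q\,c$ for all $q<\infty$, uniformly in $N$, in $\eps$, and in the indices and times on which $F$ and $c$ depend.

\section{Probabilistic Paracontrolled Structure}\label{sec:structure}

In this section and the next we fix $T>0$ and take $\eps\in(0,1]$.

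\subsection{Algebraic setting}

Let $\sH$ be $\RR^N$ with the inner product $\la u,v\ra:=\frac1N\sum_iu_iv_i$ and norm $|\cdot|$. Let $\sE$ be $\RR^N$ with the Hilbert norm $|u|_\sE^2:=u_1^2+|u|^2$. The space $\sH$ describes the population, and $\sE$ the population together with a tagged particle. Set
$$
uvw:=\tfrac13\big(\la u,v\ra w+\la v,w\ra u+\la w,u\ra v\big),
$$
and write $uv$ for the operator $w\mapsto uvw$. This trilinear product is symmetric, has norm at most $1$ on $\sH$ and on $\sE$, and satisfies $u^3=|u|^2u$.

Write $Z_{ij}$ and $Z_{ijk}$ for the Wick products $:\!Z_iZ_j\!:$ and $:\!Z_iZ_jZ_k\!:$. Define
\begin{equation}\label{eq:CQ}
\sC:=Z^3-\tfrac{N+2}NaZ,\qquad \sQ:=3ZZ-\tfrac{N+2}Na,\qquad Y:=\cI\sC .
\end{equation}
In components, $\sC_i=\frac1N\sum_kZ_{ikk}$ and $(\sQ f)_i=\frac1N\sum_j(Z_{jj}f_i+2Z_{ij}f_j)$. The products $Z_{ij}$ of independent copies play the part of the cross iterated integrals of \cite{BCD}; they make $\sQ$ of order one as $N\to\infty$. For $y:=\Phi-Z$, the system \eqref{eq:system} reads
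\begin{equation}\label{eq:y}
\cL y=-\lambda\big(\sC+\sQ y+3Zyy+y^3\big)-\lambda^2\beta(Z+y).
\end{equation}
Set $b_{ij,kl}:=b(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})$ and $\sfb_{ij,lk}(f):=b_{ij,kk}f_l+2b_{ij,lk}f_k$. The latter vanishes when $k\notin\{i,j\}$, and
\begin{equation}\label{eq:count}
\frac1{N^2}\sum_{j,k}\big(\sfb_{jj,ik}(f)+2\,\sfb_{ij,jk}(f)\big)=\frac{2N+4+4+4(N+1)}{N^2}\,bf_i=\beta f_i .
\end{equation}

\subsection{Analytical estimates}

We use the following estimates, see \cite[Chapter 2]{BChD}, \cite[Section 2]{GIP} and \cite[Appendix A]{MW}. First,
\begin{equation}\label{eq:Bony}
\begin{gathered}
\|f\prec g\|_{\alpha'}\lesssim\|f\|_\infty\|g\|_{\alpha'},\qquad
\|f\prec g\|_{\alpha+\alpha'}\lesssim\|f\|_\alpha\|g\|_{\alpha'}\quad(\alpha<0),\\
\|f\circ g\|_{\alpha+\alpha'}\lesssim\|f\|_\alpha\|g\|_{\alpha'}\quad(\alpha+\alpha'>0).
\end{gathered}
\end{equation}
If $0<\alpha<1$ and $\alpha'+\alpha''<0<\alpha+\alpha'+\alpha''$, then
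\begin{equation}\label{eq:com}
\|(f\prec g)\circ h-f(g\circ h)\|_{\alpha+\alpha'+\alpha''}\lesssim\|f\|_\alpha\|g\|_{\alpha'}\|h\|_{\alpha''}.
\end{equation}
For $t\le T$ and $\theta\ge0$ one has $\|P_tf\|_{\alpha+2\theta}\lesssim t^{-\theta}\|f\|_\alpha$. One also has $\|P_tf\|_\infty\lesssim t^{\alpha/2}\|f\|_\alpha$ if $\alpha<0$. Last, if $0<\alpha<1$, then $\|(P_t-1)f\|_\infty\lesssim t^{\alpha/2}\|f\|_\alpha$ and
\begin{equation}\label{eq:heatcom}
\|P_t(f\prec g)-f\prec P_tg\|_{\alpha+\alpha'+2\theta}\lesssim t^{-\theta}\|f\|_\alpha\|g\|_{\alpha'} .
\end{equation}
The proofs of these estimates use only Fourier supports, convolutions with scalar kernels and the triangle inequality. So they hold with the same constants for Banach space valued functions and bilinear products of norm at most $1$, provided $(fg)h=f(gh)$ in \eqref{eq:com}.

Until the end of Section \ref{sec:chaos}, vectors are measured in $\sE$ and operators in the operator norm of $\sE$. All our operators have the form $(Af)_i=cf_i+\frac1N\sum_jA_{ij}f_j$, so their norm is at most
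$$
|c|+\Big(\frac1N\sum_jA_{1j}^2+\frac1{N^2}\sum_{i,j}A_{ij}^2\Big)^{1/2}.
$$
By Minkowski's inequality, an $\cO$-bound on a norm of the scalar entries therefore gives the same bound for the vector or the operator. The scalar bounds we need are known.

\begin{prop}\label{prop:trees}
One has $\sup_{t\le T}\|\tau_t\|_\alpha=\cO(1)$ for the following pairs $(\tau,\alpha)$:
\begin{gather*}
(Z_i,-\tfrac12-\kappa),\quad(Z_{ij},-1-\kappa),\quad(\cI Z_{ij},1-\kappa),\quad(\cI Z_{ikk},\tfrac12-\kappa),\quad(Z_l\circ\cI Z_{ikk},-\kappa),\\
(Z_{ij}\circ\cI Z_{kl}-b_{ij,kl},-\kappa),\qquad\big(Z_{ij}\circ\cI Z_{lkk}-\sfb_{ij,lk}(Z),-\tfrac12-\kappa\big).
\end{gather*}
Moreover, $\|(\cI Z_{ikk})_t-(\cI Z_{ikk})_s\|_{2\kappa}=\cO(|t-s|^{1/5})$.
\end{prop}

See \cite{CC} or \cite[Theorem 1.1]{MWX} for equal indices, and \cite[Section 2]{SZZ} for general ones. The proofs bound each Wick contraction separately, and the indices only decide which contractions are present. The logarithmic constant in these works is $b':=\EE[Z_{12}\circ\cI Z_{12}]$. We may use $b$ instead, since symmetrising the sum that defines $b$ gives
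$$
0\le b'-b=\sum_{p_1+p_2+p_3=0}\frac{g(p_1)g(p_2)\big(1-\chi(\eps p_3)^2\big)}{\la p_1\ra^2+\la p_2\ra^2+\la p_3\ra^2}\lesssim\eps^2a^2\lesssim1 .
$$

\subsection{Averaging}

\begin{lem}\label{lem:average}
Let $S$ be a set of at most three indices. For each $k\le N$, let $F_k$ be a scalar random distribution that depends only on $(\omega_i)_{i\in S\cup\{k\}}$, with $\|F_k\|_\alpha=\cO(c)$. Let $\EE_k$ denote integration in $\omega_k$ if $k\notin S$, and set $\EE_k:=0$ if $k\in S$. Then
$$
\Big\|\frac1N\sum_k(F_k-\EE_kF_k)\Big\|_{\alpha-\kappa}=\cO\big(cN^{-1/2}\big).
$$
\end{lem}

\begin{proof}
The indices in $S$ contribute $\cO(c/N)$. Given $(\omega_i)_{i\in S}$, the other terms are independent and centred. Call $F$ their contribution. The Marcinkiewicz--Zygmund inequality gives $\Delta_jF(x)=\cO(cN^{-1/2}2^{-j\alpha})$. Integrating the $q$-th moment in $x$ and using Bernstein's inequality, we bound the $L^q(\Omega)$ norm of $\|\Delta_jF\|_\infty$ by $C_q\,cN^{-1/2}2^{-j(\alpha-3/q)}$. It remains to sum over $j$, with $3/q<\kappa$.
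\end{proof}

\begin{cor}\label{cor:lift}
The suprema over $[0,T]$ of
$$
\|Z\|_{-1/2-\kappa},\quad\|\sQ\|_{-1-\kappa},\quad\|\cI\sQ\|_{1-\kappa},\quad\|\sQ\circ\cI\sQ-\beta\|_{-\kappa},\quad\|Z\circ Y\|_{-\kappa}
$$
are $\cO(1)$. The following quantities are $\cO(N^{-1/2})$, the last two for each fixed $t$:
$$
\sup_{t\le T}\|Y_t\|_{9/20},\quad\sup_{s<t\le T}\frac{\|Y_t-Y_s\|_\infty}{(t-s)^{1/10}},\quad\|(Z\circ Y)_t\|_{-2\kappa},\quad\|(\sQ\circ Y-\beta Z)_t\|_{-3/5}.
$$
\end{cor}

\begin{proof}
Expand in components and distribute $\beta$ by means of \eqref{eq:count}. The first assertion is then Proposition \ref{prop:trees}. For the second, note that $\EE_kZ_{lkk}=0$ if $k\neq l$. So Lemma \ref{lem:average}, applied with the other indices frozen, gives the last two bounds. It also gives $\|Y_t\|_{1/2-2\kappa}=\cO(N^{-1/2})$ and $\|Y_t-Y_s\|_\kappa=\cO(N^{-1/2}|t-s|^{1/5})$. The first two bounds follow by interpolation and Kolmogorov's criterion.
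\end{proof}

\section{Controlled Fields and Resonant Products}\label{sec:controlled}

The three lemmas of this section are deterministic. They are weighted, vector-valued versions of estimates from \cite{CC,MW}. For $\frac15\le\alpha\le\frac{11}{10}$ and $t\le T$, set
$$
\tn f_{\alpha,t}:=\sup_{0<s\le t}\Big(\|f_s\|_{-3/5}+s^{\frac3{10}}\|f_s\|_\infty+s^{\frac3{10}+\frac\alpha2}\|f_s\|_\alpha\Big)+\sup_{0<r<s\le t}r^{\frac25}\,\frac{\|f_s-f_r\|_\infty}{(s-r)^{1/10}} .
$$
By interpolation, $\tn f_{\alpha',t}\lesssim\tn f_{\alpha,t}$ if $\alpha'\le\alpha$. Source terms are measured by
$$
[f]_{1,t}:=\big\|s^{3/10}\|f_s\|_{-11/10}\big\|_{L^{20}((0,t),ds)},\qquad[f]_{2,t}:=\big\|s^{9/10}\|f_s\|_{-3/5}\big\|_{L^{20}((0,t),ds)} .
$$

\begin{lem}\label{lem:Schauder}
One has
$$
\tn{P_\cdot f_0}_{11/10,t}\lesssim\|f_0\|_{-3/5},\qquad\tn{If}_{3/5,t}\lesssim[f]_{1,t},\qquad\tn{If}_{11/10,t}\lesssim[f]_{2,t}.
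$$
\end{lem}

\begin{proof}
The first bound follows from the heat estimates. For the others, let $(\alpha,\alpha',\eta)$ be $(\frac35,-\frac{11}{10},\frac3{10})$ or $(\frac{11}{10},-\frac35,\frac9{10})$, and normalise the norm of $f$ to $1$. In both cases $\frac{\alpha-\alpha'}2$ and $\eta$ are less than $\frac{19}{20}$, and $\theta:=\frac{19}{20}+\frac{\alpha'}2-\eta\ge-\frac14$. For $\rho\in[-\frac35,\alpha]$, H\"older's inequality gives
$$
\|(If)_s\|_\rho\lesssim\int_0^s(s-r)^{-(\rho-\alpha')/2}\|f_r\|_{\alpha'}\,dr\lesssim s^{\theta-\rho/2},
$$
and likewise $\|(If)_s\|_\infty\lesssim s^\theta$. This bounds the first supremum, and the second one when $s-r\ge r$. When $s-r\le r$, write $(If)_s-(If)_r=(P_{s-r}-1)(If)_r+\int_r^sP_{s-\tau}f_\tau\,d\tau$. The $L^\infty$ norm of this sum is at most a constant times
$$
(s-r)^{1/10}r^{\theta-1/10}+r^{-\eta}(s-r)^{\theta+\eta}\lesssim(s-r)^{1/10}r^{-2/5},
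$$
since $\theta+\eta\ge\frac1{10}$.
\end{proof}

\begin{lem}\label{lem:resonant}
Let $A,A'$ be operator-valued or scalar fields, let $c\in\RR$, and set
$$
M:=\sup_{[0,T]}\Big\{\big(\|A\|_{-1-\kappa}+\|A'\|_{-1-\kappa}+\|\cI A'\|_{1-\kappa}\big)^2+\|A\circ\cI A'-c\|_{-\kappa}\Big\}.
$$
Then $\big\|\big(A\circ I(A'\succ f)-cf\big)_t\big\|_{-\kappa}\lesssim M\,t^{-1/2}\,\tn f_{1/5,t}$.
\end{lem}

\begin{proof}
Normalise $\tn f_{1/5,t}=1$, so that $\|f_t\|_{1/5}\le t^{-2/5}$. We have $I(A'\succ f)_t=(IA')_t\succ f_t+R_t$, with
$$
R_t=\int_0^t\Big\{P_{t-s}(A'_s\succ f_t)-(P_{t-s}A_s')\succ f_t\Big\}ds+\int_0^tP_{t-s}\big(A'_s\succ(f_s-f_t)\big)ds .
$$
By \eqref{eq:heatcom} and the time regularity of $f$,
$$
\|R_t\|_{11/10}\lesssim M^{1/2}\int_0^t(t-s)^{-19/20-\kappa/2}s^{-2/5}\,ds\lesssim M^{1/2}t^{-2/5},
$$
which bounds $A_t\circ R_t$. By \eqref{eq:com}, $A_t\circ((IA')_t\succ f_t)$ differs from $(A\circ IA')_tf_t$ by a term of norm $\lesssim Mt^{-2/5}$. Last, $(IA')_t=(\cI A')_t-P_t(\cI A')_0$ and $\|P_t(\cI A')_0\|_{11/10}\lesssim M^{1/2}t^{-1/10}$. Hence $\|(A\circ IA')_t-c\|_{-\kappa}\lesssim Mt^{-1/10}$, and we multiply by $f_t$.
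\end{proof}

\begin{lem}\label{lem:ZY}
For any smooth fields $Z,Y$ with values in $\sE$ or $\sH$, set $M:=\|Z\|_{-1/2-\kappa}\|Y\|_{9/20}+\|Z\circ Y\|_{-2\kappa}$. Then $\|ZY\|_{-1/2-\kappa}\lesssim M$ and $\|ZYY\|_{-1/2-\kappa}\lesssim M\|Y\|_{9/20}$.
\end{lem}

\begin{proof}
By \eqref{eq:Bony}, only $(YY)\circ Z$ needs an argument. Write $YY=2\,Y\prec Y+Y\circ Y$. The second term is in $\cC^{9/10}$, so \eqref{eq:Bony} applies to it. By \eqref{eq:com} and the symmetry of the trilinear product, $(Y\prec Y)\circ Z$ may be replaced by $(Z\circ Y)Y$, to which \eqref{eq:Bony} applies too.
\end{proof}

\section{Solving the Mean Field Equation}\label{sec:MF}

In this section $\eps\in[0,1]$, and we drop the particle index. We view random fields as functions with values in $L^2(\Omega)$, and set $|F|_*:=\sup_x\|F(x)\|_{L^2(\Omega)}$.

For deterministic $f$, the variable $\int Z_tf$ is Gaussian, with variance $\lesssim\|f\|^2_{H^{-1}}\lesssim\|f\|^2_{L^{6/5}}$. This defines $VZ_t$ for every deterministic $V\in L^\infty$, even when $\eps=0$. The $L^{6/5}$ norms of the kernels of $P_\tau$ and $\Delta_j$ are $\lesssim\tau^{-1/4}$ and $\lesssim2^{j/2}$, so
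\begin{equation}\label{eq:VZ}
|P_\tau(VZ_t)|_*\lesssim\tau^{-1/4}\|V\|_\infty,\qquad\|VZ_t\|_{-1/2-\kappa}=\cO(\|V\|_\infty).
\end{equation}
Since $|1-\chi(\eps p)|\lesssim\eps^\kappa\la p\ra^\kappa$, the same argument with $H^{-1+\kappa}$ in place of $H^{-1}$ gives
\begin{equation}\label{eq:VZeps}
\big|P_\tau\big(V(Z^\eps_t-Z^0_t)\big)\big|_*\lesssim\eps^\kappa\tau^{-\frac14-\frac\kappa2}\|V\|_\infty,\qquad\|V(Z_t^\eps-Z_t^0)\|_{-3/5}=\cO(\eps^\kappa\|V\|_\infty).
\end{equation}
Let $\mathcal F_t$ be generated by $\phi$ and the noise up to time $t$, and set $X_0:=\phi-Z_0$.

\begin{defn}\label{def:solution}
A \textbf{solution} of \eqref{eq:MF} on $[0,T]$ is a pair $(\Psi=Z+X,\mu)$ with the following properties. The field $X$ is adapted and continuous from $(0,T]\times\TT^3$ to $L^2(\Omega)$. The function $\mu$ is deterministic and continuous on $(0,T]\times\TT^3$. The quantity $t^{3/10}|X_t|_*+t^{3/5}\|\mu_t\|_\infty$ is bounded, and for $0<t\le T$, pointwise on $\TT^3$,
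$$
X_t=P_tX_0-\lambda I\big(\mu(X+Z)\big)_t,\qquad\mu_t=\lim_{\delta\downarrow0}\EE\big[(P_\delta\Psi_t)^2-(P_\delta Z_t)^2\big].
$$
\end{defn}

We prove Theorem \ref{thm:MF} together with the bound
\begin{equation}\label{eq:Xbound}
\tn X_{11/10,T}=\cO(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:MF}]
\textbf{Step 1. A closed system.} For $0\le t_0<t$, the first equation gives
\begin{equation}\label{eq:X}
X_t=P_{t-t_0}X_{t_0}-\lambda\int_{t_0}^tP_{t-r}\big(\mu_r(X_r+Z_r)\big)dr .
\end{equation}
Apply $P_\delta$, multiply by $P_\delta Z_t$, and use $\EE[Z_t|\mathcal F_r]=P_{t-r}Z_r$. By \eqref{eq:VZ} and dominated convergence, $\EE[P_\delta X_t\,P_\delta Z_t]$ converges to
\begin{equation}\label{eq:sigma}
\sigma_t=\EE\big[P_{t-t_0}Z_{t_0}\,P_{t-t_0}X_{t_0}\big]-\lambda\int_{t_0}^t\EE\Big[P_{t-r}Z_r\;P_{t-r}\big(\mu_r(X_r+Z_r)\big)\Big]dr .
\end{equation}
So solving \eqref{eq:MF} amounts to solving \eqref{eq:X}--\eqref{eq:sigma} for $(X,\sigma)$, with $\mu=2\sigma+\rho$ and $\rho:=\EE[X^2]$. By Cauchy--Schwarz and \eqref{eq:VZ},
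\begin{equation}\label{eq:sigmabound}
\|\sigma_t\|_\infty\lesssim\frac{|P_{t-t_0}X_{t_0}|_*}{(t-t_0)^{1/4}}+\int_{t_0}^t\|\mu_r\|_\infty\Big(\frac{|X_r|_*}{(t-r)^{1/4}}+\frac1{(t-r)^{1/2}}\Big)dr .
\end{equation}

\textbf{Step 2. Local well-posedness.} Assume that $|P_\tau X_{t_0}|_*\le M_0\tau^{-3/10}$ for $\tau\le1$, with $M_0\ge1$. This holds for $t_0=0$ by the assumption on the data, and for $t_0>0$ with $M_0=1+|X_{t_0}|_*$. For $\tau_0\le1$, we work with the norm
$$
\sup_{0<\tau\le\tau_0}\big(\tau^{3/10}|X_{t_0+\tau}|_*+\tau^{3/5}\|\sigma_{t_0+\tau}\|_\infty\big).
$$
The first terms of \eqref{eq:X} and \eqref{eq:sigma} have norm $\lesssim M_0$, as $\frac14+\frac3{10}<\frac35$. On the ball of radius $M\ge1$ we have $\|\mu_{t_0+r}\|_\infty\lesssim M^2r^{-3/5}$. The two integrals, at time $t_0+\tau$, are then bounded by
$$
CM^3\int_0^\tau(\tau-r)^{-\ell/4}\,r^{-3/5}\big(r^{-3/10}+(\tau-r)^{-1/4}\big)dr\lesssim M^3\tau^{1/10-\ell/4},
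$$
with $\ell=0$ and $\ell=1$ respectively. So they have norm $\lesssim M^3\tau_0^{2/5}$. As they are polynomial in $(X,\sigma)$, the same computation bounds their Lipschitz constant by $CM^2\tau_0^{2/5}$. We get a unique solution on an interval whose length depends only on $M_0$. By \eqref{eq:VZeps}, the solutions for $\eps$ and for $0$ differ in this norm by at most
$$
C(M_0)\Big(\eps^\kappa+\sup_{\tau\le1}\tau^{3/10}\big|P_\tau(X^\eps_{t_0}-X^0_{t_0})\big|_*\Big),
$$
and the supremum is $\lesssim\eps^\kappa$ when $t_0=0$.

\textbf{Step 3. A priori bound.} Let $\eps>0$. Step 2 gives $t_1\in(0,1]$, independent of $\eps$, such that the solution exists on $[0,2t_1]$, with $\rho$ and $\sigma$ bounded on $[t_1,2t_1]$ uniformly in $\eps$. For $t\ge2t_1$ in the interval of existence, set
$$
M:=t_1^{-1}+\|\rho_{t_1}\|_\infty+\sup_{t_1\le r\le t}\|\sigma_r\|_\infty .
$$
Mollify the equation $\cL X=-\lambda\mu(X+Z)$ in space, multiply it by the mollified field, take expectations and remove the mollification. We get, in the sense of distributions,
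$$
(\partial_t-\Delta)\rho\le-2\lambda(2\sigma+\rho)(\sigma+\rho).
$$
The right-hand side is non-positive where $\rho\ge2|\sigma|$. The maximum principle gives $\rho\le2M$ on $[t_1,t]$, hence $|X|_*\le(2M)^{1/2}$ and $|\mu|\le4M$ there. For $t'\in[2t_1,t]$, apply \eqref{eq:sigmabound} between the times $t'-1/M\ge t_1$ and $t'$:
$$
\|\sigma_{t'}\|_\infty\lesssim M^{1/4}M^{1/2}+M\big(M^{1/2}M^{-3/4}+M^{-1/2}\big)\lesssim M^{3/4}.
$$
Thus $M\le C+CM^{3/4}$, and $M$ is bounded uniformly in $t$ and $\eps$.

We can therefore iterate Step 2 on overlapping intervals of a fixed length. At each iteration, the stability estimate of Step 2 transfers the bound to $\eps=0$. This gives global existence and uniqueness for all $\eps\in[0,1]$, the bound on $\mu^\eps$, and $\sup_{t\le T}t^{3/5}\|\mu_t^\eps-\mu_t^0\|_\infty\lesssim\eps^\kappa$.

\textbf{Step 4. Pathwise regularity.} Once $\mu$ is known, the equation for $X$ is linear. By \eqref{eq:VZ}, $\|X_0\|_{-3/5}+[\mu Z]_{2,T}=\cO(1)$. By Lemma \ref{lem:Schauder},
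$$
\tn{I(\mu f)}_{11/10,t}^{20}\lesssim\int_0^t\tn f_{11/10,s}^{20}\,ds .
$$
So the Picard series for $X$ converges pathwise in $\tn\cdot_{11/10,T}$, and \eqref{eq:Xbound} follows. The difference $X^\eps-X^0$ solves the same linear equation, with initial condition and source of size $\cO(\eps^\kappa)$ by \eqref{eq:VZeps} and Step 3. Hence $\tn{X^\eps-X^0}_{11/10,T}=\cO(\eps^\kappa)$. Since $Z^\eps$ converges to $Z^0$ in $L^q(\Omega;C([0,T];\cC^{-3/5}))$, the proof is complete.
\end{proof}

\section{Propagation of Chaos}\label{sec:chaos}

We take $\eps\in(0,1]$ and write $X=(X_i)_{i\le N}$, with $X_i:=\Psi^\eps_i-Z_i$. Each $X_i$ is a function of $\omega_i$, and $\cL X=-\lambda\mu(Z+X)$.

\subsection{The Defect of the Independent Copies}

Comparing the last equation with \eqref{eq:y}, we are led to the defect
$$
D:=\sQ X+3ZXX+X^3-\mu(Z+X).
$$
It is not enough to show that $D$ is small, since $ID$ is too rough to be multiplied by $\sQ$. We also estimate that product.

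\begin{prop}\label{prop:defect}
One can write $D=D'+D''$ with
$$
[D']_{1,T}+[D'']_{2,T}+[\sQ\circ ID-\beta X]_{2,T}=\cO(N^{-1/2}).
$$
\end{prop}

\begin{proof}
We have $D_l=\frac1N\sum_kD_{lk}$, where
$$
D_{lk}:=Z_{kk}X_l+2Z_{lk}X_k+2Z_kX_kX_l+(X_k^2-\mu)(Z_l+X_l).
$$
For $k\ne l$ we have $Z_{lk}=Z_lZ_k$, so
\begin{equation}\label{eq:centred}
\EE_kD_{lk}=(2\sigma+\rho-\mu)(Z_l+X_l)=0 .
\end{equation}
Set $D^\succ_{lk}:=Z_{kk}\succ X_l+2Z_{lk}\succ X_k$ and $D^\sharp_{lk}:=D_{lk}-D^\succ_{lk}$. We claim that
\begin{equation}\label{eq:Dlk}
\|D^\succ_{lk}(t)\|_{-1-\kappa}=\cO(t^{-3/10}),\qquad\|D^\sharp_{lk}(t)\|_{-1/2-\kappa}=\cO(t^{-9/10}).
\end{equation}
The first bound follows from \eqref{eq:Bony} and \eqref{eq:Xbound}. For the second, we go through the terms.

$\bullet$ The remaining parts of $Z_{kk}X_l$ and $Z_{lk}X_k$ are bounded by means of $\|X_i(t)\|_{11/10}=\cO(t^{-17/20})$.

$\bullet$ The terms $Z_kX_kX_l$ and $X_k^2Z_l$ are bounded by means of $\|X_iX_j(t)\|_{3/5}=\cO(t^{-9/10})$.

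$\bullet$ The term $(X_k^2-\mu)X_l$ is $\cO(t^{-9/10})$ in $L^\infty$, and $\mu Z_l$ is covered by \eqref{eq:VZ}.

Set $D'_l:=\frac1N\sum_k(1-\EE_k)D^\succ_{lk}$ and $D''_l:=\frac1N\sum_k(1-\EE_k)D^\sharp_{lk}$, with the convention of Lemma \ref{lem:average} for $S=\{l\}$. By \eqref{eq:centred}, $D=D'+D''$. Lemma \ref{lem:average} at each fixed time and Minkowski's inequality give the first two bounds.

For the third, \eqref{eq:count} gives
$$
(\sQ\circ ID-\beta X)_i=\frac1{N^2}\sum_{j,k}\big(R_{jj,ik}+2R_{ij,jk}\big),\qquad R_{ij,lk}:=Z_{ij}\circ ID_{lk}-\sfb_{ij,lk}(X).
$$
Apply Lemma \ref{lem:resonant} to the two terms of $D^\succ_{lk}$, with $c=b_{ij,kk}$ and $c=b_{ij,lk}$. This shows that $Z_{ij}\circ ID^\succ_{lk}-\sfb_{ij,lk}(X)$ is $\cO(t^{-1/2})$ in $\cC^{-\kappa}$. By \eqref{eq:Dlk} and Lemma \ref{lem:Schauder}, $\|ID_{lk}^\sharp(t)\|_{11/10}=\cO(t^{-17/20})$. Hence $\|R_{ij,lk}(t)\|_{-\kappa}=\cO(t^{-17/20})$. If $k\notin\{i,j,l\}$, the counterterm vanishes and $\EE_kR_{ij,lk}=0$ by \eqref{eq:centred}. We conclude by Lemma \ref{lem:average}, with $S=\{i,j,l\}$.
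\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For fixed $N$ and $\eps>0$, the coefficients of \eqref{eq:y} are smooth in space. Lemma \ref{lem:Schauder} gives a local solution by contraction, and the maximum principle for $|y|^2$ makes it global. So all the norms below are finite.

\textbf{Step 1. The equation for the difference.} Set $U:=\Phi-\Psi=y-X$. By \eqref{eq:y},
$$
\cL U=-\lambda(\sC+D+\sQ U+G)-\lambda^2\beta(Z+X+U),
$$
where $G:=3ZU(2X+U)+(X+U)^3-X^3$. Define
$$
u:=U+\lambda Y,\qquad v:=-\lambda I(D+\sQ\succ U),\qquad w:=u-v .
$$
Then $w_0=\Phi(0)-\phi+\lambda Y_0$. Inserting $U=-\lambda Y+v+w$ in $\sQ\circ U$, we find
\begin{equation}\label{eq:w}
\begin{split}
\cL w={}&-\lambda\big(\sQ\prec U+\sQ\circ w+G\big)\\
&+\lambda^2\Big\{(\sQ\circ Y-\beta Z)+(\sQ\circ ID-\beta X)+\big(\sQ\circ I(\sQ\succ U)-\beta U\big)\Big\}.
\end{split}
\end{equation}

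\textbf{Step 2. Estimates.} Let $R$ be the sum of $1$, of the five suprema in the first part of Corollary \ref{cor:lift}, and of $\tn X_{11/10,T}+\tn Y_{9/20,T}+\sup_{[0,T]}\|ZY\|_{-1/2-\kappa}$. Set
\begin{align*}
\delta:={}&\|\Phi(0)-\phi\|_{-3/5}+\tn Y_{9/20,T}+[ZY]'+[ZYY]_{2,T}+[\sQ\circ Y-\beta Z]_{2,T}\\
&+[D']_{1,T}+[D'']_{2,T}+[\sQ\circ ID-\beta X]_{2,T},
\end{align*}
where $[ZY]'$ is the norm of $ZY$ in $L^{20}((0,T);\cC^{-1/2-\kappa})$. By Corollary \ref{cor:lift}, Lemma \ref{lem:ZY}, \eqref{eq:Xbound} and Proposition \ref{prop:defect},
\begin{equation}\label{eq:Rdelta}
R=\cO(1),\qquad\EE[\delta^2]\lesssim1/N .
\end{equation}
Set $z(t):=\tn v_{3/5,t}+\tn w_{11/10,t}$. Then $\tn u_{3/5,t}\lesssim z(t)$ and $\tn U_{9/20,t}\lesssim(\delta\wedge R)+z(t)$. We estimate the source terms at time $s$, writing $z$ for $z(s)$.

$\bullet$ By \eqref{eq:Bony},
$$
s^{3/10}\|\sQ\succ U\|_{-11/10}+s^{21/40}\|\sQ\prec U\|_{-3/5}+s^{17/20}\|\sQ\circ w\|_{-3/5}\lesssim R(\delta+z).
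$$

$\bullet$ By Lemma \ref{lem:resonant}, $s^{1/2}\|\sQ\circ I(\sQ\succ U)-\beta U\|_{-3/5}\lesssim R^2(\delta+z)$.

$\bullet$ The cubic part of $G$ satisfies
$$
s^{9/10}\|(X+U)^3-X^3\|_\infty\lesssim\big((\delta\wedge R)+z\big)(R+z)^2\lesssim R^2(\delta+z+z^3).
$$

$\bullet$ We have $ZU(2X+U)=Zu(2X+u)-2\lambda(ZY)(X+u)+\lambda^2ZYY$. The last term is accounted for in $\delta$. Since $s^{9/10}\|u(2X+u)\|_{3/5}\lesssim z(R+z)$, the first two satisfy
\begin{align*}
s^{9/10}\|Zu(2X+u)\|_{-3/5}&\lesssim Rz(R+z),\\
s^{3/5}\|(ZY)(X+u)\|_{-3/5}&\lesssim R\,\|ZY\|_{-1/2-\kappa}+Rz .
\end{align*}
Applying Lemma \ref{lem:Schauder} to $v$ and to \eqref{eq:w}, we obtain
$$
z(t)\le C_1R^2\,h(t)^{1/20},\qquad h(t):=\delta^{20}+\int_0^t\big(z(s)+z(s)^3\big)^{20}ds .
$$

\textbf{Step 3. Conclusion.} The function $h$ is absolutely continuous. As long as $C_1R^2h^{1/20}\le1$, we have $z\le1$ and $h'\le(2C_1R^2)^{20}h$. By Gronwall's lemma there is a constant $C_2$ such that
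\begin{equation}\label{eq:stab}
z(T)+\tn U_{9/20,T}\le e^{C_2R^{40}}\delta\qquad\text{on the event }\big\{e^{C_2R^{40}}\delta\le1\big\}.
\end{equation}
Since $A/\sqrt N\le1$ and $|U_1|\le|U|_\sE$, the probability in the statement is at most
$$
\PP\big(C_2R^{40}>\tfrac12\log A\big)+\PP\big(\delta^2>A/N\big).
$$
We conclude by \eqref{eq:Rdelta} and Markov's inequality.
\end{proof}

\begin{rem}\label{rem:sharp}
The rate cannot be improved. The terms of $Y_1=\frac1N\sum_k\cI Z_{1kk}$ are orthogonal, and each has spectral density $\gtrsim\la p\ra^{-4}$ when $\eps|p|$ is small. So $\sqrt N\Delta_jY_1(T,0)$ has variance $\gtrsim2^{-j}$ when $\eps2^j$ is small. By hypercontractivity and the Paley--Zygmund inequality, its modulus exceeds $c2^{-j/2}$ with probability at least $c$, for some $c>0$. By \eqref{eq:stab}, there is $C$ such that, for large $N$, one has $\sqrt N|\Delta_ju_1(T,0)|\le C2^{-3j/5}$ with probability at least $1-c/2$. Fixing a large $j$, we see that $\sqrt N\,U_1(T)$ does not tend to $0$ in probability, for any small $\eps$.
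\end{rem}

\section{Convergence at Equilibrium}\label{sec:Gibbs}

From now on, fields take values in $\sH$, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\TT^3;\sH)$. The letters $\sC,\sQ,Y,u,v,w$ denote static analogues of the previous objects. We fix $s:=0.98$ and $\bar s:=0.985$, and let $K$ be the least positive integer with $2^{8K}\ge N$.

\subsection{The Variational Problem}

Set $\Lambda_0:=\emptyset$ and $\Lambda_j:=\{p\in\mathbb Z^3:|p|_\infty\le2^j\}$ for $j\ge1$. Write $f^{[j]}$ for the Fourier projection of $f$ on $\Lambda_j\setminus\Lambda_{j-1}$, and $f^{[\le j]}$, $f^{[<j]}$, $f^{[>j]}$ for the corresponding sums. Choose $n\ge K$ so that $g$ vanishes outside $\Lambda_n$. Set $\sg_j:=g\mathbf 1_{\Lambda_j\setminus\Lambda_{j-1}}$. For $t\in(j-1,j]$, let $J_t$ be the Fourier multiplier with symbol $\sg_j^{1/2}$.

Let $B$ consist of $N$ independent standard Brownian motions in the space of real functions with spectrum in $\Lambda_n$. Set $W_t:=\int_0^tJ_r\,dB_r$. Then $W:=W_n$ has law $\gamma_\eps^{\otimes N}$. Let $a_t$ be the variance of a component of $W_t(x)$, and define $\sC_t$ and $\sQ_t$ by \eqref{eq:CQ} with $(W_t,a_t)$ in place of $(Z,a)$. These Wick polynomials are martingales. Set
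$$
Y:=\int_0^nJ_t^2\sC_t\,dt,\qquad\Xi:=\sum_{j=1}^n\big(\sQ_jY^{[j]}\big)^{[<j]}-\beta W .
$$
For a progressively measurable drift $u$ with $\EE\int_0^n\|u_t\|^2dt<\infty$, set
$$
v:=\int_0^nJ_tu_t\,dt,\qquad F(u):=\EE\Big[\cV(W+v)+\frac12\int_0^n\|u_t\|^2dt\Big].
$$
We use the Bou\'e--Dupuis formula \cite{BD} together with F\"ollmer's optimal drift, in the form given by Lehec \cite{Lehec}: \textit{on a suitable filtered space carrying $B$, one has $F(u)\ge-\frac1N\log\EE\,e^{-N\cV(W)}$ for all $u$, with equality for a drift $u^\star$ for which $W+v$ has law $\nu^{N,\eps}$.} We call a drift \textbf{admissible} if $v$ has moments of all orders. The drift $u^\star$ is admissible, since both $W$ and $W+v$ have such moments.

The following Gaussian estimates are proved in Appendix \ref{app}.

\begin{prop}\label{prop:static}
\begin{enumerate}
\item[(i)] For $t\le j$, $\|W_t\|_\infty^2+\|\sQ_t\|_\infty=\cO(2^{(1+\kappa)j})$. Moreover, $\|W\|_{-1/2-\kappa}=\cO(1)$, and
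$$
\big\||W_j|^2-\tfrac{N+2}Na_j\big\|_\infty=\cO\big(2^{(1+\kappa)j}N^{-1/2}\big),\qquad\|W-W_j\|_{-3/5}=\cO(2^{-j/20}).
$$
\item[(ii)] $\|Y_i\|_{9/20}+\|W\circ Y\|_{-2\kappa}+\|\Xi\|_{H^{-s}}=\cO(N^{-1/2})$ for each component $Y_i$ of $Y$.
\item[(iii)] One can write $\beta=\sum_{j\le n}\beta_j$ with $0\le\beta_j\lesssim1/N$, in such a way that
$$
\sup\Big\{\Big|\int_{j-1}^j\|J_t(\sQ_tf)\|^2dt-\beta_j\Big|\ :\ \|f\|=1,\ f=f^{[\le j/10]}\Big\}=\cO(2^{-j/4}).
$$
\item[(iv)] There is $\vartheta=\cO(N^{-1/8})$ such that $\int\la W_K,f\ra^2\lesssim(1+\vartheta)\|f\|_{H^s}^2$ for all $f$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{thm:Gibbs}}

We denote by $\delta$ and $\vartheta$ non-negative random variables that do not depend on the drift and may change from line to line. They satisfy $\delta=\cO(N^{-1/2})$ and $\vartheta=\cO(N^{-c})$ for some $c>0$. We write $\doteq$ between two quantities whose expectations differ by a constant that does not depend on the admissible drift.

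\medskip\noindent\textbf{Step 1. Changes of drift.} Expanding $\cV$ gives
$$
\cV(W+v)\doteq\lambda(\sC_n,v)+\frac\lambda2(\sQ_nv,v)+\lambda(W,v^3)+\frac\lambda4\int|v|^4+\lambda^2\beta(W,v)+\frac{\lambda^2\beta}2\|v\|^2 .
$$
Set $u'_t:=u_t+\lambda J_t\sC_t$ and $w:=\int_0^nJ_tu'_t\,dt$, so that $v=w-\lambda Y$. By the martingale property,
$$
\lambda(\sC_n,v)+\frac12\int_0^n\|u_t\|^2dt\doteq\frac12\int_0^n\|u'_t\|^2dt .
$$
The fields $w^{[j]}$ and $Y^{[j]}$ are measurable at time $j$. So, in each term of the shell decomposition of $(\sQ_nv,v)$, we may evaluate $\sQ$ at any time not smaller than the two shell indices. This gives
$$
\frac\lambda2(\sQ_nv,v)+\lambda^2\beta(W,v)\doteq\frac\lambda2\big(\sQ_Kw^{[\le K]},w^{[\le K]}\big)+\lambda\sum_j\big(\sQ_jh_j,w^{[j]}\big)-\lambda^2(\Xi,w),
$$
where $h_j:=-\lambda Y^{[\le j]}+\mathbf 1_{j>K}\big(w^{[<j]}+\frac12w^{[j]}\big)$. For $t\in(j-1,j]$, set
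$$
f_j:=h_j^{[\le j/10]},\qquad\zeta_t:=J_t(\sQ_tf_j),\qquad\ell_t:=u'_t+\lambda\zeta_t .
$$
The field $f_j$ is measurable at time $j-1$. It equals $v^{[\le j/10]}$ if $j>K$, and it does not depend on the drift if $j\le K$. The martingale property gives $(\sQ_jf_j,w^{[j]})\doteq\int_{j-1}^j(\zeta_t,u_t')\,dt$, hence
$$
\lambda\sum_j\big(\sQ_jf_j,w^{[j]}\big)+\frac12\int_0^n\|u_t'\|^2dt\doteq\frac12\int_0^n\|\ell_t\|^2dt-\frac{\lambda^2}2\int_K^n\|\zeta_t\|^2dt .
$$
We now gather the low frequency terms into a square. We obtain
\begin{equation}\label{eq:F}
F(u)=F_0+\EE\big[\cA+E_1+\dots+E_5\big],
\end{equation}
where $F_0$ does not depend on the drift, and
\begin{align*}
\cA&:=\frac12\int_0^n\|\ell_t\|^2dt+\frac\lambda4\int\Big(2\big\la W_K,w^{[\le K]}\big\ra+|w|^2\Big)^2,\\
E_1&:=\frac{\lambda^2}2\Big(\beta\|v\|^2-\int_K^n\|\zeta_t\|^2dt\Big),\\
E_2&:=\lambda\sum_j\big(\sQ_j(h_j-f_j),w^{[j]}\big)-\lambda^2(\Xi,w),\\
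E_3&:=\frac\lambda2\int\Big(|W_K|^2-\frac{N+2}Na_K\Big)\big|w^{[\le K]}\big|^2,\\
E_4&:=\lambda(W-W_K,w^3)+\lambda\int\big\la W_K,w^{[>K]}\big\ra|w|^2,\\
E_5&:=-3\lambda^2\big((WY)w,w\big)+3\lambda^3(WYY,w)+\frac\lambda4\int\big(|v|^4-|w|^4-\lambda^4|Y|^4\big).
\end{align*}

\medskip\noindent\textbf{Step 2. The error terms.} Set $\sx:=\|w\|_{H^s}$ and $\sy:=\|w\|_{L^4}^2$. We claim that
\begin{equation}\label{eq:errors}
|E_1|+\dots+|E_5|\le\delta^2+\delta\sx+\vartheta(\sx^2+\sx\sy).
\end{equation}
Roman numerals refer to Proposition \ref{prop:static}. Recall that $2^K$ is of order $N^{1/8}$.

$\bullet$ By (iii), $\int_K^n\|\zeta_t\|^2dt$ differs from $\sum_{j>K}\beta_j\|f_j\|^2$ by at most $\vartheta\|v\|^2$. Moreover,
$$
0\le\beta\|v\|^2-\sum_{j>K}\beta_j\|f_j\|^2=\sum_{j\le K}\beta_j\|v\|^2+\sum_{j>K}\beta_j\big\|v^{[>j/10]}\big\|^2\lesssim\frac KN\|v\|_{H^{2/5}}^2 .
$$
As $\|v\|_{H^{2/5}}\lesssim\delta+\sx$ by (ii), we get $|E_1|\le\delta^2+\vartheta\sx^2$.

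$\bullet$ We have $\|h_j-f_j\|\lesssim2^{-j/25}(\delta+\mathbf 1_{j>K}\sx)$ and $\|w^{[j]}\|\lesssim2^{-sj}\sx$. Since $1+\kappa-s<\frac1{25}$, (i) and (ii) give $|E_2|\le\delta\sx+\vartheta\sx^2$.

$\bullet$ By (i), $|E_3|\le\vartheta\sx^2$.

$\bullet$ Since $s>\frac35$, the Littlewood--Paley decomposition gives, for fields $A$ and $f$ with values in two spaces in duality,
$$
\Big|\int A\cdot f\Big|\lesssim\|A\|_{-3/5}\Big(\|f\|_{L^1}+\sup_h|h|^{-s}\|f(\cdot+h)-f\|_{L^1}\Big).
$$
By H\"older's inequality, the bracket is $\lesssim\sx$ for $f=w$ and $\lesssim\sx\sy$ for $f=w^3$. It is $\lesssim\sx^2$ for $f=w\otimes w$, measured in trace norm. Hence
$$
|E_4|\lesssim\big(\|W-W_K\|_{-3/5}+2^{-sK}\|W_K\|_\infty\big)\sx\sy\le\vartheta\sx\sy .
$$

$\bullet$ By (i), (ii) and Lemma \ref{lem:ZY}, $\|WY\|_{-3/5}+\|WYY\|_{-3/5}+\|Y\|_\infty\le\delta$. The first two terms of $E_5$ are then bounded by the above duality. The last one is $\lesssim\|Y\|_\infty^3\sx+\|Y\|_\infty^2\sx^2+\|Y\|_\infty\sx\sy$. This proves \eqref{eq:errors}.

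\medskip\noindent\textbf{Step 3. Coercivity.} Set $\cE:=\|w\|_{H^{\bar s}}^2+\sy^2$. We have $w=\int_0^nJ_t(\ell_t-\lambda\zeta_t)\,dt$. By orthogonality of the shells, $\|\int_0^nJ_t\ell_t\,dt\|_{H^1}^2\lesssim\cA$. Since $\bar s+\kappa<1$, (i) gives
\begin{equation}\label{eq:zeta}
\int_0^n\|J_t\zeta_t\|_{H^{\bar s}}dt\lesssim\sum_j2^{(\bar s-2)j}\big(\|Y\|+\mathbf 1_{j>K}\|w\|\big)\int_{j-1}^j\|\sQ_t\|_\infty dt\le\delta+\vartheta\|w\| .
\end{equation}
So $\|w\|_{H^{\bar s}}^2\lesssim\cA+\delta^2+\vartheta\sx^2$. By the definition of $\cA$ and (iv), $\sy^2\lesssim\cA+(1+\vartheta)\sx^2$. Combining the two bounds, we get
\begin{equation}\label{eq:coercive}
\cE\lesssim\cA+\delta^2+\vartheta\sx^2 .
\end{equation}
We have $\sx\lesssim\cE^{1/2}$. Interpolating between $H^{\bar s}$ and $L^2$, and using $\|w\|\le\cE^{1/4}$, we also have $\sx\lesssim\cE^{1/2-c}$ for some $c>0$. Thus $\sx^2+\sx\sy\le C\min(\cE,\cE^{1-c})$. For any fixed $\eta>0$, Young's inequality gives
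$$
\vartheta(\sx^2+\sx\sy)\le\eta\,\cE+C_\eta\,\vartheta^{1/c}\,\mathbf 1_{\{C\vartheta>\eta\}} .
$$
The last term is bounded by a multiple of any large power of $\vartheta$, so it is of the form $\delta^2$. Taking $\eta$ small in \eqref{eq:coercive}, and then in \eqref{eq:errors}, we find $\cE\lesssim\cA+\delta^2$ and $\sum_k|E_k|\le\frac12\cA+\delta^2$. By \eqref{eq:F}, every admissible drift satisfies
\begin{equation}\label{eq:twosided}
\EE[\cE]\lesssim\EE[\cA]+\frac1N,\qquad\frac12\EE[\cA]-\frac CN\le F(u)-F_0\le\frac32\EE[\cA]+\frac CN .
\end{equation}

\medskip\noindent\textbf{Step 4. A competitor.} Define a drift, shell after shell, by
$$
u'_t:=-\lambda\zeta_t\,\mathbf 1_{\{\|\sQ_t\|_\infty\le2^{3j/2}\}},\qquad t\in(j-1,j].
$$
Then $\|w^{[j]}\|\lesssim2^{-j/2}(\|Y\|+\|w^{[<j]}\|)$, so $\|w\|\lesssim\|Y\|$ by the discrete Gronwall lemma. In particular this drift is admissible. By \eqref{eq:zeta}, $\|w\|_{H^{\bar s}}\le\delta$. By (iv) and the embedding $H^{\bar s}\subset L^4$, the second term of $\cA$ is $\cO(1/N)$. As for the first one, $\ell_t$ vanishes unless $\|\sQ_t\|_\infty>2^{3j/2}$, so
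$$
\int_0^n\|\ell_t\|^2dt\lesssim\|Y\|^2\sum_j2^{-5j}\int_{j-1}^j\|\sQ_t\|_\infty^4\,dt=\cO(1/N).
$$
Hence $F(u^\star)\le F_0+C/N$.

\medskip\noindent\textbf{Step 5. Conclusion.} By \eqref{eq:twosided}, the optimal drift satisfies $\EE[\cE]\lesssim1/N$, hence $\sum_i\EE\|w_i\|^2_{H^{\bar s}}\lesssim1$. By (ii), $\sum_i\EE\|Y_i\|_{9/20}^2\lesssim1$. Both $H^{\bar s}$ and $\cC^{9/20}$ embed in $H^{2/5}\cap\cC^{-3/5}$. So $(W+v,W)$ is a coupling with the required bound, and a uniform random permutation of the labels makes it exchangeable. The first $k$ components then carry a fraction $k/N$ of the cost. For fixed $N$, the laws of $(W,v)$ are tight in $(H^{-3/5})^{2N}$, and the bound passes to limit points by Fatou's lemma. \qed

\appendix
\section{Proof of Proposition \ref{prop:static}}\label{app}

All the fields below are stationary in space and belong to the Wiener chaoses of order at most five. By hypercontractivity, it is enough to estimate second moments. Pointwise bounds give $L^\infty$ bounds through Bernstein's inequality, as in Lemma \ref{lem:average}. That lemma applies here with $\omega_i$ the $i$-th component of $B$.

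Assertion (i) follows in this way from $a_j\lesssim2^j$, from $|W_j(x)|^2-a_j=\cO(a_jN^{-1/2})$, and from $|\Delta_kW(x)|=\cO(2^{k/2})$.

\medskip\noindent\textbf{Step 1. Chaoses of order at least two.} Fix $j$ and set $G(p):=\la p\ra^{-2}\mathbf 1_{|p|\le C2^j}$. One has $\|G\|_{\ell^1}\lesssim2^j$, $G^{*2}(p)\lesssim\la p\ra^{-1}$ and $G^{*3}\lesssim j$. So, for $2\le d\le5$,
$$
G^{*d}(p)\lesssim j\,2^{(d-2)j}\la p\ra^{-1}\mathbf 1_{|p|\lesssim2^j}.
$$
Let $A$ and $A'$ be Wick monomials of degrees $k$ and $k'$ in the components of $W_t$ and $W_{t'}$, with $t,t'\le j+C$. Consider
$$
\Theta:=\sum_{q,q'}M(q,q')\,\widehat A(q)\,\widehat{A'}(q')\,e_{q+q'},\qquad|M|\lesssim2^{-2j}.
$$
By Wick's formula, the component $\Theta_d$ of $\Theta$ in the chaos of order $d=k+k'-2r$ is a finite sum of terms with $r$ contractions. The $p$-th Fourier coefficient of such a term is a sum, over $p_1+\dots+p_d=p$, of Wick products of $d$ Fourier coefficients of $W_t$ or $W_{t'}$. Its weights are $\lesssim2^{-2j}\|G\|_{\ell^1}^r$. Hence, for $d\ge2$,
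\begin{equation}\label{eq:chaos}
\EE\big|\widehat\Theta_d(p)\big|^2\lesssim2^{(2r-4)j}G^{*d}(p)\lesssim j\,2^{(k+k'-6)j}\la p\ra^{-1}\mathbf 1_{|p|\lesssim2^j}.
\end{equation}

\medskip\noindent\textbf{Step 2. The double contraction.} Let $\Gamma_t$ and $g_t$ be the covariance and the spectral density of a component of $W_t$. Set $c_N:=6(N+2)/N^2$. The count \eqref{eq:count} gives $\EE[\sQ_{t'}(x)\sQ_t(x')]=c_N\Gamma_t(x-x')^2\,\mathrm{Id}$ for $t\le t'$. Define
$$
\beta_j(p):=c_N\int_{j-1}^j(g_t*g_t*\sg_j)(p)\,dt,\qquad\beta_j:=\beta_j(0).
$$
Since $\partial_tg_t=\sg_j$ on $(j-1,j)$, we have $\sum_j\beta_j=c_N\int_0^n\!\int\Gamma_t^2\,\partial_t\Gamma_t\,dt=\beta$. We claim that
\begin{equation}\label{eq:betaj}
0\le\beta_j(p)\lesssim N^{-1},\qquad|\beta_j(p)-\beta_j|\lesssim N^{-1}2^{-j}|p| .
\end{equation}
The first bound follows from $\sg_j\lesssim2^{-2j}$ and $\|g_t\|_{\ell^1}\lesssim2^j$. It implies the second one when $|p|>2^{j-3}$. For $|p|\le2^{j-3}$, the difference $\sg_j(p-q)-\sg_j(-q)$ vanishes unless $|q|$ is of order $2^j$, where $(g_t*g_t)(q)\lesssim2^{-j}$. Moreover, $\sum_q|\sg_j(p-q)-\sg_j(-q)|\lesssim|p|$. Indeed, a unit shift changes $\sg_j$ by $O(2^{-3j})$ at each interior point of the shell, and by $O(2^{-2j})$ at $O(2^{2j})$ boundary points. This proves \eqref{eq:betaj}.

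\medskip\noindent\textbf{Step 3. Proof of (ii).} Write $Y_i=\frac1N\sum_lY_{il}$, where $Y_{il}:=\int_0^nJ_t^2\big(:\!W_{t,i}W_{t,l}^2\!:\big)dt$. This field is centred in $\omega_l$ if $l\ne i$.

By \eqref{eq:chaos} with $(k,k')=(0,3)$, the spectral density of $Y_{il}$ is $\lesssim j2^{-4j}$ on the $j$-th shell. So $\|Y_{il}\|_{1/2-\kappa}=\cO(1)$. By \eqref{eq:chaos} with $(k,k')=(1,3)$, the block $\Delta_r$ of the resonant product of a component of $W$ with $Y_{il}^{[j]}$ has variance $\lesssim j2^{2(r-j)}\mathbf 1_{r\le j+C}$. Summing the square roots over $j$, we see that the resonant product with $Y_{il}$ is $\cO(1)$ in $\cC^{-\kappa}$. Lemma \ref{lem:average} now gives the bounds on $Y_i$ and $W\circ Y$.

Each component of $\sQ_jY^{[j]}$ is a sum of averages of products of a Wick monomial of degree two with some $Y_{il}^{[j]}$. By \eqref{eq:chaos} with $(k,k')=(2,3)$, the parts of order three and five of such a product have mean square $H^{-s}$ norm $\lesssim j2^{(1-2s)j}$. The square roots of these bounds are summable in $j$. When the other indices are frozen, the terms for which $l$ differs from them are orthogonal. This gains the factor $N^{-1/2}$.

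It remains to treat the first chaos of $\Xi$. Since $\sQ_t$ is the derivative of $\sC_t$ with respect to $W_t$, the first chaos of $\sQ_j(x)\sC_t(x')$ is $\EE[\sQ_j(x)\sQ_t(x')]W_t(x')$. For $p\in\Lambda_{j-1}$ and $t\ge j-1$ we have $\widehat W_t(p)=\widehat W(p)$. So, for $p$ in the $r$-th shell, the first chaos of $\widehat\Xi(p)$ is
$$
\Big(\sum_{j>r}\big(\beta_j(p)-\beta_j\big)-\sum_{j\le r}\beta_j\Big)\widehat W(p).
$$
By \eqref{eq:betaj} the bracket is $O(r/N)$, so this part of $\Xi$ is $\cO(1/N)$ in $H^{-s}$.

\medskip\noindent\textbf{Step 4. Proof of (iii).} In the Fourier basis, the quadratic form $f\mapsto\int_{j-1}^j\|J_t(\sQ_tf)\|^2dt$ has the operator-valued coefficients
$$
\int_{j-1}^j\ \sum_{q+q'=p'-p}\widehat\sQ_t(q)\,\sg_j(q'+p)\,\widehat\sQ_t(q')\,dt .
$$
Their means are $\mathbf 1_{p=p'}\beta_j(p)\,\mathrm{Id}$. By \eqref{eq:chaos} with $(k,k')=(2,2)$, applied to the scalar entries, their centred parts are $\cO(j^{1/2}2^{-j})$ in operator norm. Only $O(2^{6j/10})$ pairs $(p,p')$ occur in (iii). Summing over them and using \eqref{eq:betaj} gives the result.

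\medskip\noindent\textbf{Step 5. Proof of (iv).} Write $W_K=\sum_{p\in\Lambda_K}g(p)^{1/2}\,\eta_p\,\tilde e_p$, where $(\tilde e_p)$ is the real trigonometric basis and the $\eta_p$ are independent standard Gaussian vectors of $\RR^N$. The Gram matrix $(\la\eta_p,\eta_{p'}\ra)$ differs from the identity, in Hilbert--Schmidt norm, by $\vartheta=\cO(|\Lambda_K|N^{-1/2})=\cO(N^{-1/8})$. For a scalar function $V$, the quantity $\|VW_K\|_{H^{-s}}^2$ is the trace of the product of this matrix with the Gram matrix of the functions $g(p)^{1/2}V\tilde e_p$ in $H^{-s}$. The latter is non-negative, so
$$
\|VW_K\|_{H^{-s}}^2\le(1+\vartheta)\sum_pg(p)\|V\tilde e_p\|_{H^{-s}}^2\lesssim(1+\vartheta)\|V\|_{L^2}^2\ \sup_q\sum_p\frac1{\la p\ra^2\la p+q\ra^{2s}} .
$$
The supremum is finite because $2+2s>3$. Since $\int V\la W_K,f\ra=(VW_K,f)$, assertion (iv) follows by duality. \qed

\end{document}
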